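\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\sN}{\mathsf N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Finiteness of physical measures]{Existence and finiteness of physical measures for typical volume hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the statistical part of Palis' global conjecture, in the $C^1$ topology, for tame diffeomorphisms in every dimension and for diffeomorphisms of three-manifolds away from the Newhouse phenomenon. A dense set of these systems has finitely many ergodic physical measures, whose basins cover Lebesgue almost every point. No uniformly expanding or contracting direction is required.
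\end{abstract}

\maketitle

\section{Introduction}

In this paper we study whether the statistics of almost all orbits of a typical diffeomorphism are described by finitely many measures. For $C^2$ Axiom A systems this is the theorem of Sinai, Ruelle and Bowen. Palis \cite{palis} conjectured that it holds for a dense set of all systems.

Rodriguez Hertz, Rodriguez Hertz, Tahzibi and Ures \cite{rrtu} proved that a transitive $C^{1+\alpha}$ surface diffeomorphism has at most one SRB measure, and pointed to existence and finiteness as the general problem. For $C^\infty$ surface diffeomorphisms, existence follows from a positive Lyapunov exponent on a set of positive area \cite{burguet,bcs}. In higher dimension, the known results assume information on the exponents \cite{abv,bv,bob}, or partial hyperbolicity with a one-dimensional center \cite{cy,cyz}; see also \cite{tz}. Tsujii \cite{tsujii} obtained the conclusion of Palis' conjecture for generic partially hyperbolic surface endomorphisms. In the $C^1$ topology it is known for generic hyperbolic attractors \cite{qiu}. On the other hand, a robustly transitive diffeomorphism is only known to have a dominated splitting whose extremal bundles contract and expand volume \cite{bdp}. As far as we know, it was open whether a dense set of such maps has even one physical measure.

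We show that volume expansion along the last bundle is enough for existence and finiteness, after a $C^1$-small perturbation.

\subsection{Statement of results}

Let $M$ be a closed Riemannian manifold of dimension $d$, with normalized volume $m$. The \emph{basin} of a $g$-invariant probability $\mu$ is the set of $x$ such that $\frac1n\sum_{j<n}\delta_{g^j(x)}\to\mu$. The measure is \emph{physical} if its basin has positive volume. We say that $g$ has \emph{finite statistics} if it has finitely many ergodic physical measures whose basins cover $m$-almost all of $M$.

\begin{definition}
A compact $f$-invariant set $K$ is \emph{volume expanding} if it has a dominated splitting $T_KM=E\oplus F$, with $F\ne0$ and possibly $E=0$, such that $|\det Df^\ell|_{F}|\ge2$ on $K$ for some $\ell\geq 1$.
\end{definition}

The bundle $F$ may contain contracted vectors, and $E$ may contain expanded ones. In \S\ref{ss.noise} we define a random diffeomorphism $H$, depending on an integer $k_0$, whose $C^1$ distance to the identity is $O(1/k_0)$.

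\begin{theorem}\label{t.local}
Let $K$ be a volume expanding set of $f\in\diff^1(M)$. There is a compact neighborhood $V$ of $K$ such that, for every large $k_0$, almost surely the map $g=f\circ H$ has the following property. There are finitely many ergodic physical measures whose basins contain $m$-almost every point of $\bigcap_{j\ge0}g^{-j}(V)$.
\end{theorem}

\begin{theorem}\label{t.global}
Suppose that every chain recurrence class of $f\in\diff^1(M)$ is a hyperbolic sink or is volume expanding. Then, for every large $k_0$, almost surely $f\circ H$ has finite statistics. In particular $f$ is a $C^1$ limit of diffeomorphisms with finite statistics.
\end{theorem}

\subsection{Palis' conjecture}

A $C^1$-generic diffeomorphism is \emph{tame} if it has finitely many chain recurrence classes.

\begin{theorem}\label{t.tame}
A $C^1$-generic diffeomorphism $f$ of a closed manifold is a $C^1$ limit of diffeomorphisms with finite statistics in each of these cases:
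\begin{enumerate}
\item $f$ is tame;
\item $f$ has finitely many sinks and is not approximated by diffeomorphisms with a homoclinic tangency.
\end{enumerate}
In particular, finite statistics is $C^1$-dense among robustly transitive diffeomorphisms, in every dimension.
\end{theorem}

In dimension three, the only case left is the Newhouse phenomenon.

\begin{theorem}\label{t.three}
Let $\dim M=3$. A $C^1$-generic diffeomorphism of $M$ has infinitely many sinks or sources, or it is a $C^1$ limit of diffeomorphisms with finite statistics.
\end{theorem}

These results fall short of the whole conjecture. We do not treat the Newhouse domain, nor the stability statements in \cite{palis}. The perturbation $H$ is only $C^1$, so we obtain physical measures and do not claim that they are SRB. We also do not prove uniqueness in the transitive case, which fails for particular maps \cite{kan}.

The proof goes as follows. The map $H$ is a composition of independent bumps at all dyadic scales. Freezing the bumps larger than $2^{-q}$, and drawing the others afresh at each step, gives a Markov chain $P_q$. An orbit of $g$ behaves like this chain until it comes back within about $2^{-q}$ of its past. Each $P_q$ has finitely many almost invariant sets. The main point is that their number cannot increase from one scale to the next. It therefore stabilizes, and this forces the convergence of Birkhoff averages.

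Several ideas have antecedents. Finiteness for a fixed level of independent noise is classical, see \cite{araujo}. Random choices of a single map appear in \cite{tsujii} and \cite{kh}, where close returns are also a main difficulty. Lemma \ref{l.query} is a form of Berman's local nondeterminism \cite{berman}. Comparing a frozen environment with a resampled one through the intersections of independent paths is familiar for random walks in random environment \cite{bs}. Proposition \ref{p.compare} uses a resampling argument in the spirit of \cite{vc}.

\section{Preliminaries}

Until \S\ref{ss.global} we fix $f$ and $K$ as in Theorem \ref{t.local}. The letters $C,c$ denote positive constants that do not depend on the scales under consideration.

\subsection{Volume estimates}

Given maps $g_0,g_1,\dots$, write $g^{(j)}=g_{j-1}\circ\dots\circ g_0$.

\begin{lemma}\label{l.volume}
There are a compact neighborhood $V$ of $K$, a $C^1$ neighborhood $\cU$ of $f$ and $a,\delta>0$ with the following property. Let $g_j\in\cU$, and let $B,B'$ be balls of radius $\rho\le\delta$. Let $Y\subset B$ be a Borel set such that $g^{(n)}Y\subset B'$ and, for $j<n$, the set $g^{(j)}Y$ lies in $V$ and has diameter at most $\delta$. Then $m(Y)\le Ce^{-an}\rho^d$.
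\end{lemma}

\begin{proof}
Let $u=\dim F$. Using an adapted metric \cite{gourmelon}, take a thin, strictly invariant cone field around a continuous extension of $F$. If $E=0$, the cone is the whole tangent space. For $V,\cU,\delta$ small, two facts hold by uniform continuity. First, if a chord of length at most $\delta$ based in $V$ lies in the cone, in the exponential chart, then so does its image under any map of $\cU$. Second, along $n$ steps spent in $V$, the Jacobian on any $u$-plane of the cone is at least $ce^{an}$.

Foliate $B$ by parallel $u$-discs in the direction of $F$, and let $\Delta$ be one of them. All the chords of $g^{(n)}(Y\cap\Delta)$ lie in the cone. So this set is a Lipschitz graph inside $B'$, and its $u$-volume is at most $C\rho^u$. Hence $Y\cap\Delta$ has $u$-volume at most $Ce^{-an}\rho^u$. Now apply Fubini's theorem.
\end{proof}

This is the set $V$ of Theorem \ref{t.local}. Fix a Lipschitz constant $\Lambda\ge30$ for all maps of $\cU$ and their inverses, and put $\kappa=a/(4\log\Lambda)$.

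\begin{lemma}\label{l.escape}
Let $t$ be small, and let $Z$ be a union of at most $t^{-\kappa}$ balls of radius $t$. For all $g_j\in\cU$,
$$m\{x: g^{(j)}x\in Z\cap V\text{ for }0\le j\le n\}\le Ct^{-\kappa}e^{-an/2}.$$
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\log(\delta/2t)/\log\Lambda\rfloor$. Partition the set according to the balls visited at the times that are multiples of $\ell$. There are at most $t^{-\kappa(n/\ell+1)}\le t^{-\kappa}e^{an/2}$ pieces. Each has diameter at most $\delta$ at all times up to $n$, so Lemma \ref{l.volume} applies to it with $\rho=\delta$.
\end{proof}

\subsection{The random perturbation}\label{ss.noise}

For $k\ge k_0$, let $t=2^{-k}$ and choose a maximal $t$-separated set $\cZ_k\subset M$. An index $b=(k,z)$ with $z\in\cZ_k$ has \emph{level} $k$, \emph{scale} $t$, \emph{core} $K_b=B(z,t)$ and \emph{domain} $B_b=B(z,4t)$. The cores of each level cover $M$.

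Let the \emph{variables} $\tau_b$ be independent and uniform in the unit ball of $\mathbb R^d$. Fix a smooth function $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. In normal coordinates at $z$, set
$$h_b(v)=v+k^{-2}t\,\chi(|v|/t)\,\tau_b .$$
Let $H_k$ be the composition, in a fixed order, of all the $h_b$ of level $k$. Their supports have bounded overlap. So $H_k$ is $Ck^{-2}2^{-k}$-close to the identity in $C^0$, is $Ck^{-2}$-close in $C^1$, and has second derivatives $O(2^k)$. Put
$$H_{<q}=H_{k_0}\circ\dots\circ H_{q-1}.$$
The second derivatives of $H_{<q}$ are $O(2^q)$, so $d_{C^1}(H_{<q+1},H_{<q})=O(q^{-2})$. Hence $H_{<q}$ converges in $C^1$ to a diffeomorphism $H$. Write $H=H_{<q}\circ H_{\ge q}$ and $G_q=f\circ H_{<q}$. We take $k_0$ so large that $H$, $H_{<q}$ and their inverses are $2$-Lipschitz, and $f\circ H$ and $G_q$ always belong to $\cU$.

The fine levels act first, so a point has moved by at most $Ck^{-2}t$ when $h_b$ is applied. This gives two properties, for $H$ as well as for $H_{<q}$ and the indices of level less than $q$.
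\begin{itemize}
\item[(N1)] $H(x)$ depends only on the variables $\tau_b$ with $x\in B_b$.
\item[(N2)] Fix all the variables except $\tau_b$. On $K_b$ we have $H(x)=\Phi(v(x)+k^{-2}t\tau_b)$, where $\Phi$ and $v$ are uniformly bi-Lipschitz and do not depend on $\tau_b$. Thus the law of $H(x)$ has density at most $Ck^{2d}t^{-d}$. As a function of $x\in K_b$, this law is $Ck^2/t$-Lipschitz in total variation.
\end{itemize}

\subsection{The Markov chains}

Fix the variables of level less than $q$. The chain $P_q$ moves from $x\in V$ to $G_q(\zeta(x))$, where $\zeta$ is a new independent copy of $H_{\ge q}$ at each step. From $x\notin V$ it is killed. We also write $P_q$ for its sub-Markov kernel, which acts on functions from the left and on measures from the right. Functions vanish on a killed chain.

Let $q$ be large, and put
$$\sigma=2^{-q},\qquad L=q^{2d+2}.$$
By (N2):
\begin{itemize}
\item[(P1)] $P_q(x,\cdot)$ is supported in $B(G_qx,\sigma)$ and has density at most $L\sigma^{-d}$.
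\item[(P2)] There is a non-random set $\cN_q\subset V$ of at most $C\sigma^{-2d}$ points such that, for every $x\in V$, some $x'\in\cN_q$ satisfies $\|P_q(x,\cdot)-P_q(x',\cdot)\|\le L\sigma$.
\end{itemize}

\section{Close returns}

An orbit may visit a region several times, and each visit reveals some of the variables there. The first lemma bounds the cost of these visits.

\begin{lemma}\label{l.query}
Let $\Omega\subset M$ and $\sigma\le t\le2^{-k_0}$. Freeze any set of variables that contains no $\tau_b$ of scale at most $t$ with $K_b\cap\Omega\ne\emptyset$. Let $x_1,x_2,\dots$ be points of $\Omega$, where $x_j$ is a measurable function of $H_{<q}(x_1),\dots,H_{<q}(x_{j-1})$ and may be undefined. Then, for every ball $B$ of radius $\rho\ge\sigma$,
$$\PP\big(x_j\text{ is defined and }H_{<q}(x_j)\in B\big)\le L^j(\rho/t)^d.$$
\end{lemma}

\begin{proof}
We may assume $\rho\le t$, and we use induction on $j$. Reveal successively the variables whose domains contain $x_1,\dots,x_{j-1}$. By (N1) they determine $x_j$, and the remaining free variables keep their law. Let
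$$\Delta=\min\big(t,\ \min_{i<j}\dist(x_i,x_j)\big).$$
If $\Delta\ge40\sigma$, take $b$ of scale in $(\Delta/20,\Delta/10]$ with $x_j\in K_b$. Then $\tau_b$ is free and has not been revealed. By (N2), the conditional probability of $H_{<q}(x_j)\in B$ is at most
\begin{equation}\label{e.fresh}
Cq^{2d}\big(\rho/\max(\Delta,\rho)\big)^d.
\end{equation}
If $\Delta<40\sigma$, this bound holds trivially.

The case $\Delta=t$ contributes at most $Cq^{2d}(\rho/t)^d$. Otherwise $\Delta=\dist(x_i,x_j)$ for some $i<j$. Then $\max(\Delta,\rho)\in[w,2w)$ for one of at most $q$ numbers $w=\rho,2\rho,4\rho,\dots$. In that case $H_{<q}(x_j)\in B$ forces $H_{<q}(x_i)$ to lie in the concentric ball of radius $5w$. This last event is determined by the revealed variables, and by induction its probability is at most $L^i(5w/t)^d$. Multiplying by \eqref{e.fresh} and summing over $i$ and $w$, we get in total at most $Cq^{2d+1}L^{j-1}(\rho/t)^d\le L^j(\rho/t)^d$.
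\end{proof}

Let $t=2^{-k}$. We call $z\in\cZ_k$ \emph{$N$-returning} if $\dist(G_k^lz,z)\le\Lambda^{2N}t$ for some $1\le l\le N$. The paths of $P_q$, $q\ge k$, are $t$-pseudo-orbits of $G_k$. So, if $z$ is not $N$-returning, their visits to $B(z,11t)$ are more than $N$ steps apart.

Let $\cR(k,N)$ be the event that at most $2^{N\log^2k}$ points of $\cZ_k$ are $N$-returning. It depends only on the levels less than $k$.

\begin{lemma}\label{l.returning}
For large $k$ and all $N\geq1$, we have $\PP(\cR(k,N))\ge1-1/k$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l.query} with $q=k$, $\Omega=M$, top scale $2^{-k_0}$ and $x_j=G_k^{j-1}z$. It shows that $z$ is $N$-returning with probability at most $k^{CN}2^{-kd}$. There are at most $C2^{kd}$ points $z$, and Markov's inequality concludes.
\end{proof}

At level $p$ we use the notation
$$r=2^{-p},\qquad T_*=\lfloor2^{p^{0.1}}\rfloor,\qquad \cR'_p=\cR(p,\lceil p^{0.9}\rceil).$$
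A \emph{collision} in a family of paths is a pair of positions, with different times or on different paths, at distance at most $10r$.

\begin{lemma}\label{l.collision}
Let $p$ be large, and fix the levels less than $p$ so that $\cR'_p$ holds. Two independent $P_p$-chains with initial law $m$ have a collision during their first $2T_*$ steps with probability at most $2^{-p^{0.85}}$.

Suppose instead that, at some of the steps, some or all of the levels $\ge p$ are read from one common random sample. The resulting process can be coupled with the independent chains so that they agree up to the first collision. Hence it satisfies the same bound, on average over the sample.
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $10r$. After one step from any $y$, the chain has density at most $p^Cr^{-d}$ in a ball of radius $r$. The following steps are independent maps of $\cU$, and the images of that ball have diameter at most $\delta$ during $cp$ steps. Lemma \ref{l.volume} and the Markov property give
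\begin{equation}\label{e.spread}
P_p^{s+1}(y,B)\le p^Ce^{-a\min(s,cp)}\qquad(s\ge0).
\end{equation}
Also $mP_p^s(B)\le C\Lambda^{ds}r^d$. Together these bounds give $mP_p^s(B)\le2^{-c'p}$ for all $s$, with $c'>0$.

Put $N=\lceil p^{0.9}\rceil$. A given pair of positions on different paths collides with probability at most $2^{-c'p}$. For a pair on one path more than $N$ steps apart, \eqref{e.spread} gives the bound $p^Ce^{-aN}$. If the pair is at most $N$ steps apart, the earlier position is within $r$ of an $N$-returning point, and this has probability at most $2^{N\log^2p-c'p}$. Summing over all pairs proves the first assertion.

For the second, expose the steps one at a time. By (N1), a step taken before the first collision uses only variables of the sample that have not been read yet.
\end{proof}

\section{Comparison of consecutive scales}

\subsection{Domination by the iterates of the volume}

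We first show that every starting point behaves, up to a factor $\sigma^{-o(1)}$, like a random one. Let $C_0$ be an integer with $aC_0/2>2d+2$, and put
$$n=C_0q,\qquad D=2^{q^{0.7}},\qquad \nu=\sum_{i<n}mP_q^i,\qquad \cR''_q=\cR(\lceil q^{0.6}\rceil,\lceil q^{0.5}\rceil).$$

\begin{proposition}\label{p.domination}
Let $q$ be large. Conditionally on $\cR''_q$, with probability at least $1-2^{-q^2/2}$ we have
\begin{equation}\label{e.domination}
P_q^n(x,S)\le D\,\nu(S)+\sigma^{1/2}\quad\text{for all }x\in M\text{ and all Borel }S.
\end{equation}
\end{proposition}

\begin{proof}
Write $P=P_q$, $k=\lceil q^{0.6}\rceil$, $t=2^{-k}$ and $N=\lceil q^{0.5}\rceil$. Freeze the levels less than $k$. Fix $x$ and a Borel set $S$ with $m(S)>0$. For a non-random Borel set $W$, let $P_W$ be the chain that is also killed on $W$, and put
$$\pi_W=P_W^n(x,S),\qquad \nu_W=\sum_{i<n}mP_W^i(S),\qquad F_l=\sup_W\EE\big[(\pi_W/\nu_W)^l\big].$$
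Note that $\nu_W\ge m(S)$, and that $\nu_W$ decreases when $W$ increases. We claim that
\begin{equation}\label{e.moment}
F_l\le2^{q^{0.65}}F_{l-1}\qquad(1\le l\le q^2).
\end{equation}

The number $\pi_W^l$ is the probability that $l$ independent $P_W$-chains from $x$ are all in $S$ at time $n$. Call $z\in\cZ_k$ \emph{available} if it is not $N$-returning and the first $l-1$ chains avoid $B(z,3t)$. At most $2^{N\log^2k}+Cq^3\le t^{-\kappa}$ points are unavailable. Let $Z$ be the union of the $t$-balls around them, and let $(X_j)$ be the last chain.

\emph{Case 1: $X_1,\dots,X_{n-1}\in Z$.} Condition on $P$ and on the other chains. Apply (P1) to the first and last steps, and Lemma \ref{l.escape} to the others. The probability of this case, together with $X_n\in S$, is at most
$$C(L\sigma^{-d})^2t^{-\kappa}e^{-an/2}m(S)\le m(S)\le\nu_W.$$
So this case contributes at most $F_{l-1}$ to $F_l$.

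\emph{Case 2: $X$ visits $B(z,t)$ before time $n$, for an available $z$.} The chain visits $B(z,3t)$ at most $h=\lceil n/N\rceil+1$ times. Put $w=t/(h+1)$. For some $\rho\in\{t,t+w,\dots,t+hw\}$, it avoids the annulus $B'\setminus\Omega$, where
$$\Omega=B(z,\rho),\qquad B'=B(z,\rho+w).$$
Fix $z$ and $\rho$, and put $W'=W\cup B'$. Given $P$, let $\varpi$ be the probability that a $P_W$-chain from $x$ avoids the annulus, visits $\Omega$ between $1$ and $h$ times before time $n$, and is in $S$ at time $n$. The contribution of $(z,\rho)$ is at most
\begin{equation}\label{e.contribution}
\EE\big[\pi_{W'}^{\,l-1}\,\nu_{W'}^{-l}\,\varpi\big].
\end{equation}
Leave free the variables of scale at most $w/100$ whose cores meet the $\sigma$-neighborhood of $\Omega$, and freeze the rest. The domains of the free variables lie in $B'$. So $P_{W'}$, $\pi_{W'}$ and $\nu_{W'}$ are now constant.

Let $\mathcal E$ be the event that the $s$-th visit to $\Omega$ occurs at time $i$, before any visit to the annulus. Let $\zeta_j$ be the copy of $H_{\ge q}$ used at step $j$, and fix $\zeta_0,\dots,\zeta_{i-1}$. Between its visits to $\Omega$, the chain uses no free variable. Thus Lemma \ref{l.query} applies to the points $\zeta_j(X_j)$ of the first $s-1$ visits, followed by $X_i$. It gives
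$$\PP\big(\mathcal E,\ G_qX_i\in B(y,\sigma)\big)\le CL^h(\sigma/w)^d\quad\text{for all }y.$$
The map $\zeta_i$ is independent of all this. By (P1), the law of $X_{i+1}$ on $\mathcal E$ has density at most $CL^{h+1}w^{-d}$. If this visit is the last one, the remaining $n-i-1$ steps are steps of $P_{W'}$. Summing over $i$ and $s$, the mean of $\varpi$ over the free variables is at most $ChL^{h+1}w^{-d}\nu_{W'}$. Hence \eqref{e.contribution} is at most $ChL^{h+1}w^{-d}F_{l-1}$.

There are at most $Cht^{-d}$ pairs $(z,\rho)$, and $h\le C\sqrt q$. This proves \eqref{e.moment}.

Take $l=q^2$, and let $\theta_x$ be the density of $P^n(x,\cdot)$ with respect to $\nu$. The measure $\nu$ is equivalent to $m$, and the bound on $F_l$ is uniform in $S$. Applying it to the atoms of finer and finer partitions, Fatou's lemma gives $\EE\int\theta_x^l\,dm\le2^{lq^{0.65}}$. So, with probability at least $1-2^{-q^2}$, we have $m\{\theta_x>D\}\le2^{-q^2}$. By (P1), the mass of this set for $P^n(x,\cdot)$ is then at most $\sigma$. A union bound over $x\in\cN_q$ and (P2) finish the proof.
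\end{proof}

It follows that there are few essentially different functions of the form $P_q^{2n}u$.

\begin{lemma}\label{l.net}
Suppose that \eqref{e.domination} holds and $10\sigma^{1/2}\le\eps\le1$. The functions $P_q^{2n}u$, with $u:M\to[0,1]$ Borel, can be covered by $\exp\big((Dn/\eps)^{C}\big)$ balls of radius $\eps$ in the supremum norm.
\end{lemma}

\begin{proof}
Let $\mathcal K$ have kernel $\min(\theta_x(y),D)$ with respect to $\nu$. It is sub-Markov, and $|P_q^{2n}u-\mathcal K^2u|\le2\sigma^{1/2}$. The mass of $\nu$ is at most $n$. So $\mathcal K$ has Hilbert--Schmidt norm at most $Dn$ on $L^2(\nu)$, and norm at most $D\sqrt n$ from $L^2(\nu)$ to the bounded functions.

At most $(Dn/\gamma)^2$ singular values of $\mathcal K$ exceed $\gamma$. Therefore each $\mathcal Ku$ lies within $\gamma\sqrt n$ of the ball of radius $Dn^{3/2}$ in a fixed subspace of at most that dimension. Take $\gamma=\eps/(4Dn)$, cover this ball by balls of radius $\gamma\sqrt n$, and apply $\mathcal K$ once more.
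\end{proof}

\subsection{Frozen and resampled variables}

Fix a large $p_0$ and put $p_{i+1}=\lfloor p_i^{1.1}\rfloor$. By Lemma \ref{l.returning} and the Borel--Cantelli lemma, almost surely $\cR'_{p_i}$ and $\cR''_{p_i}$ hold for all large $i$. The next proposition is the main ingredient of the proof.

\begin{proposition}\label{p.compare}
Almost surely, the following holds for all large $i$. Let $p=p_i$, $q=p_{i+1}$, $P=P_q$ and $P'=P_p$. For all $x\in M$, all $j\le T_*$ and all Borel $u:M\to[0,1]$,
\begin{equation}\label{e.compare}
\big|P^{2n}P'^{\,j}P^{2n}u(x)-P^{4n+j}u(x)\big|\le1/T_* .
\end{equation}
\end{proposition}

\begin{proof}
Here $r,T_*$ refer to $p$, while $\sigma,n,D$ refer to $q$. Put
$$\eps=\frac1{2T_*},\qquad J=\lceil2^{p^{0.78}}\rceil,\qquad\beta=2^{-p^{0.79}}.$$
Note that $D\le2^{p^{0.77}}$. Let $\omega$ denote the variables of level less than $q$. Those of level in $[p,q)$ are called \emph{middle} variables. A \emph{hybrid chain} takes some steps of $P$, then some steps of $P'$, then steps of $P$ again, with at most $2T_*$ steps in all. The steps of $P$ read the middle variables from $\omega$, and the steps of $P'$ draw them afresh.

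\emph{Step 1: collisions from an arbitrary point.} Call $\omega$ \emph{good} if:
\begin{itemize}
\item $\cR'_p$, $\cR''_q$ and \eqref{e.domination} hold;
\item for every choice of the switching times, two independent hybrid chains with initial law $m$ have a collision with probability at most $2^{-p^{0.8}}$.
\end{itemize}
By Proposition \ref{p.domination}, Lemma \ref{l.collision} and Markov's inequality, almost surely $\omega$ is good for all large $i$. For good $\omega$, a hybrid chain with initial law $m$ is in a given ball of radius $10r$ at a given time with probability at most $C2^{-p^{0.8}/2}$. Indeed, two chains in the same ball of radius $5r$ collide.

Now start a hybrid chain at any point $x$, with $2n$ steps of $P$, then $j\le T_*$ steps of $P'$, then $2n$ steps of $P$. Call a position \emph{late} if its time is at least $2n$. For good $\omega$:
\begin{itemize}
\item[(a)] for each $y\in M$, some late position is within $10r$ of $y$ with probability at most $\beta$;
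\item[(b)] some late position collides with another position of the chain with probability at most $\beta$.
\end{itemize}
Indeed, by \eqref{e.domination}, the law of the chain from time $n$ on is bounded by $D$ times a sum of $n$ laws of final segments of hybrid chains with initial law $m$, up to an error $\sigma^{1/2}$. This gives (a), and it gives (b) for pairs of times that are both at least $n$. For the remaining pairs, condition on the first $n$ steps and apply \eqref{e.domination} at $X_n$. All these bounds are $O(Dn^2T_*2^{-p^{0.8}/2})$, which is smaller than $\beta$.

\emph{Step 2: inserting paths in the environment.} Fix $x\in\cN_q$ and $j\le T_*$. Given $\omega$, run $J$ independent chains from $x$, each with $2n$ steps of $P$ followed by $j$ steps of $P'$. Let $Y_1,\dots,Y_J$ be their endpoints. The positions from which a step of $P'$ is taken are called \emph{special}.

We build a new configuration $\tilde\omega$ by changing some middle variables. First expose the steps of $P$ of all the chains. Mark every middle variable whose domain contains the starting point of one of these steps, and keep its value. Then expose the steps of $P'$ one at a time. At each of them, every unmarked middle variable whose domain contains the current position receives the value drawn for that step, and is marked. All other variables keep their values.

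Condition on the levels less than $p$ and on the copies of $H_{\ge q}$ used at all steps. In this procedure, each middle variable of $\tilde\omega$ is read from a uniform variable that has not been examined before. Thus $\tilde\omega$ has the law of $\omega$, and is independent of those copies.

Let $\tilde P$ be the kernel $P_q$ defined by $\tilde\omega$. Run $J$ chains from $x$ for $2n+j$ steps of $\tilde P$, with the same copies of $H_{\geq q}$. Given $\tilde\omega$, their endpoints $\tilde Y_l$ are independent with law $\tilde P^{2n+j}(x,\cdot)$. Let $\mathcal D$ be the event that $\cR''_q$ holds and that
\begin{equation}\label{e.deviation}
\Big|\frac1J\sum_l\tilde P^{2n}u(\tilde Y_l)-\tilde P^{4n+j}u(x)\Big|>\frac\eps2\quad\text{for some }u:M\to[0,1].
\end{equation}
The event $\cR''_q$ is the same for $\omega$ and $\tilde\omega$. Proposition \ref{p.domination}, Lemma \ref{l.net} and Hoeffding's inequality give
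$$\PP(\mathcal D)\le2^{-q^2/2}+2\exp\big((Dn/\eps)^C-cJ\eps^2\big)\le2^{-q^2/3}.$$

\emph{Step 3: a failure of the comparison produces $\mathcal D$.} Fix a good $\omega$, and suppose that the left side of \eqref{e.compare} exceeds $\eps$ for some $u$. Let $W$ be the union of the $8r$-balls around the special positions. By (N1), $\tilde P(y,\cdot)=P(y,\cdot)$ for $y\notin W$. With conditional probability at least $1/2$, all of the following hold:
\begin{enumerate}
\item no special position collides with another position of the $J$ chains;
\item for every $l$, a $P$-chain from $Y_l$ meets $W$ within $2n$ steps with probability at most $\eps/10$;
\item a new $P$-chain from $x$ meets $W$ within $4n+j$ steps with probability at most $\eps/10$;
\item $\frac1J\sum_lP^{2n}u(Y_l)$ is within $\eps/10$ of $P^{2n}P'^{\,j}P^{2n}u(x)$.
\end{enumerate}
For (1)--(3), recall that special positions are late. We use (b) for two positions on the same chain or on its continuation, and (a) for positions on independent chains. With Markov's inequality, the probability of failure is $O(J^2T_*\beta/\eps)=o(1)$. Item (4) follows from Chebyshev's inequality.

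By (1), every special step has been copied in $\tilde\omega$, so $\tilde Y_l=Y_l$ for all $l$. By (2), $|\tilde P^{2n}u(Y_l)-P^{2n}u(Y_l)|\le\eps/10$. By (3), $|\tilde P^{4n+j}u(x)-P^{4n+j}u(x)|\le\eps/10$. With (4), this gives \eqref{e.deviation}.

So the good $\omega$ for which the left side of \eqref{e.compare} exceeds $\eps$, for the given $x,j$ and some $u$, have probability at most $2\PP(\mathcal D)$. Sum over the $O(\sigma^{-2d}T_*)$ pairs $(x,j)$ and use the Borel--Cantelli lemma. Finally, (P2) extends the estimate from $\cN_q$ to all $x$.
\end{proof}

\section{Physical measures}

\subsection{Counting almost invariant sets}

\begin{definition}
A \emph{$T$-trap} of a sub-Markov kernel $P$ is a pair $(\mu,A)$, formed by a probability measure and a Borel set, such that $\mu P^j(A)\ge1-1/T$ for all $0\le j\le T$. We denote by $\sN(P,T)$ the largest number of $T$-traps with pairwise disjoint sets.
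\end{definition}

The number $\sN(P,T)$ does not increase with $T$. For $P=P_q$ and $T\ge2$ it is finite, because (P1) gives $m(A)\ge\sigma^d/(2L)$.

\begin{proposition}\label{p.count}
Almost surely there is an integer $N_0\ge0$ such that, for every $\alpha\ge2$, we have $\sN(P_{p_i},p_i^\alpha)=N_0$ for all large $i$.
\end{proposition}

\begin{proof}
We use the notation of Proposition \ref{p.compare}, with $i$ large, and put $T=q^\alpha\le T_*$. Let $(\mu_s,A_s)$ be disjoint $T$-traps of $P$, and let $\varphi_s=P^{2n}1_{A_s}$. Since $\sum_s\varphi_s\le1$, the sets $A'_s=\{\varphi_s>1/2\}$ are disjoint. For $j\le T/4$ we have $4n+j\le T$, so \eqref{e.compare} gives
$$\mu_sP^{2n}P'^{\,j}(\varphi_s)\ge1-2/T,\qquad\text{and hence}\qquad\mu_sP^{2n}P'^{\,j}(A'_s)\ge1-4/T.$$
Normalizing $\mu_sP^{2n}$, we obtain disjoint $(T/4)$-traps of $P'$. As $T/4\ge p^{1.05\alpha}$,
$$\sN(P_q,q^\alpha)\le\sN(P_p,p^{1.05\alpha})\le\sN(P_p,p^\alpha).$$
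Thus $\sN(P_{p_i},p_i^\alpha)$ is eventually equal to a constant $N(\alpha)$, and $N(\alpha)=N(1.05\alpha)$. Since $N(\alpha)$ is monotone, it does not depend on $\alpha$.
\end{proof}

\subsection{Time averages}

The next lemma concerns an arbitrary sub-Markov chain $(X_j)$ on $M$ and a large integer $T$. An \emph{observable} is a Borel function $\psi$ of $(X_0,\dots,X_T)$ with values in $[0,1]^s$. We use the maximum norm on $\mathbb R^s$, and write
$$\psi_j=\psi(X_j,\dots,X_{j+T}),\qquad \bar\psi_l=T^{-30}\sum_{j=l}^{l+T^{30}-1}\psi_j .$$

\begin{lemma}\label{l.averages}
Let $T$ be large, depending only on $s$, and suppose that $\sN(P,T)=\sN(P,T^{2100})=N$. For every observable $\psi$ there is a set $\mathcal C\subset[0,1]^s\cap\frac1T\mathbb Z^s$ of at most $N$ points with the following property. For any initial law, with probability at least $1-2/T$, either the chain is killed by time $T^3$, or some $\xi\in\mathcal C$ satisfies
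\begin{equation}\label{e.averages}
\frac1j\sum_{l<j}|\bar\psi_l-\xi|\le\frac7T\qquad\text{for all }T^{40}\le j\le T^{2000}.
\end{equation}
\end{lemma}

\begin{proof}
Constants may depend on $s$. Take $N$ disjoint $T^{2100}$-traps $(\mu_i,A_i)$. Replace each $\mu_i$ by the normalized average of its first $T^{2100}$ iterates. Then
$$\|\mu_iP-\mu_i\|\le CT^{-2100},\qquad\mu_i(A_i)\ge1-T^{-2100}.$$
So, up to negligible errors, the chain with initial law $\mu_i$ is stationary and alive during the times considered below.

\emph{Step 1: the traps cannot be split.} Put $u(x)=\EE_x\big[T^{-20}\sum_{j<T^{20}}\psi_j\big]$, so that $|Pu-u|\le T^{-20}$. For a coordinate $v$ of $u$,
$$\EE_{\mu_i}\big(v(X_1)-v(X_0)\big)^2=(\mu_iP-\mu_i)(v^2)-2\mu_i\big(v(Pv-v)\big)\le CT^{-20}.$$
Let $\xi_i$ be the vector of $\mu_i$-medians of the coordinates of $u$. We claim that
\begin{equation}\label{e.median}
\mu_i\{|u-\xi_i|>1/T\}\le T^{-6}.
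\end{equation}
If not, there are a coordinate $v$ and an interval of length $1/T$ such that $v$ lies on each side of the interval with $\mu_i$-probability at least $cT^{-6}$. Since $\EE_{\mu_i}|v(X_1)-v(X_0)|\le CT^{-10}$, some value $y$ inside the interval is crossed in one step with probability at most $CT^{-9}$.

Condition $\mu_i$ on $\{v>y\}$. The chain then leaves $A_i\cap\{v>y\}$ within $T$ steps with probability at most $CT^{6}\cdot T\cdot T^{-9}\le1/T$. The same holds for $\{v\le y\}$. This gives $N+1$ disjoint $T$-traps, a contradiction.

\emph{Step 2: averages inside a trap.} Start with law $\mu_i$, and divide $[0,T^{30})$ into $T^{10}$ blocks of length $T^{20}$. Up to an error $T^{-19}$, the average of $\psi_j$ over a block is determined at the end of the block, and its conditional mean is the value of $u$ at the start. By \eqref{e.median}, the proportion of starts with $|u-\xi_i|>1/T$ exceeds $1/T$ with probability at most $CT^{-5}$. Azuma's inequality then gives
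$$\PP_{\mu_i}\big(|\bar\psi_0-\xi_i|>4/T\big)\le CT^{-5}.$$
Let $\mathcal B_i$ be the event that, for some $j\in[T^{39},T^{2000}]$, more than $j/T$ of the indices $l<j$ satisfy $|\bar\psi_l-\xi_i|>4/T$. Markov's inequality at the powers of two gives $\PP_{\mu_i}(\mathcal B_i)\le CT^{-4}\log T$. Hence
$$\Gamma_i=\{x\in A_i:\PP_x(\mathcal B_i)\le1/T\}$$
has $\mu_i$-measure at least $1-T^{-2}$, and $(\mu_i,\Gamma_i)$ is a $T$-trap.

\emph{Step 3: reaching a trap.} Let $\Gamma=\bigcup_i\Gamma_i$. Since $\sN(P,T)=N$, no pair $(\delta_x,M\setminus\Gamma)$ is a $T$-trap. So, from any point, the chain is killed or meets $\Gamma$ within $T$ steps with probability at least $1/T$. It therefore does so by time $T^3$ with probability at least $1-e^{-T}$. Apply the strong Markov property at the first visit to $\Gamma$. Rounding the $\xi_i$ to the grid, we obtain \eqref{e.averages}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.local}]
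Let $T_i=p_i^2$ and $V_\infty=\bigcap_{j\ge0}g^{-j}(V)$. Fix a continuous $\psi:M\to[0,1]^s$. Let $\mathcal C_i$ be a smallest subset of the finite grid that satisfies the conclusion of Lemma \ref{l.averages} for $P_{p_i}$, $T_i$ and the initial law $m$, if there is one. We take the first such set in a fixed order, so that $\mathcal C_i$ is a measurable function of the levels less than $p_i$. By Proposition \ref{p.count}, almost surely $\mathcal C_i$ exists and has at most $N_0$ points for all large $i$.

\emph{Convergence.} Fix the levels less than $p_i$ so that $\mathcal C_i$ exists and $\cR'_{p_i}$ holds. Choose the other levels at random, and choose $x$ with law $m$. By Lemma \ref{l.collision}, the $g$-orbit of $x$, killed outside $V$, can be coupled with the chain $P_{p_i}$ for $T_i^{2001}$ steps, with error at most $2^{-p_i^{0.85}}$. So the probability that $x\in V_\infty$ and \eqref{e.averages} fails for every $\xi\in\mathcal C_i$ is at most $3/T_i$.

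These bounds are summable. Hence, almost surely, for $m$-almost every $x\in V_\infty$ and all large $i$, the orbit of $x$ satisfies \eqref{e.averages} with some $\xi_i(x)\in\mathcal C_i$. In particular
$$\Big|\frac1j\sum_{l<j}\psi(g^lx)-\xi_i(x)\Big|\le\frac8{T_i}\qquad\text{for }T_i^{40}\le j\le T_i^{2000}.$$
Consecutive ranges of $j$ overlap. So the Birkhoff averages converge, and the limit is within $C/T_i$ of $\mathcal C_i$ for all large $i$.

\emph{Finiteness.} Among any $N_0+1$ of these limits, two are within $2C/T_i$ of each other for infinitely many $i$, and so they coincide. Thus there are at most $N_0$ limits. Apply this to the initial segments of a dense sequence of continuous functions $M\to[0,1]$. Almost surely, the empirical measures of almost every $x\in V_\infty$ converge to a measure $\mu_x$, which takes at most $N_0$ values. After discarding a null set, each value has a basin of positive volume.

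\emph{Ergodicity.} Let $\psi$ be a function of the dense sequence, and let $\Psi_i$ be the square of the average of $\psi$ over the first $T_i^{30}$ positions of a path. By \eqref{e.averages}, the time averages of $\Psi_i$ along the orbit of $x$ are within $C/T_i$ of $\xi_i(x)^2$ at the times in $[T_i^{40},T_i^{2000}]$.

The function $\Psi_i$ is an observable for every $i'$ with $T_{i'}\ge T_i^{30}$, and the first such $i'$ satisfies $T_{i'}^{40}\le T_i^{2000}$. Repeat the convergence argument for all these pairs $(i,i')$. The errors $3/T_{i'}$ are still summable. It follows that, for large $i$, the limit of the time averages of $\Psi_i$ is also within $C/T_i$ of $\xi_i(x)^2$. Therefore
$$\int\Big(T_i^{-30}\sum_{l<T_i^{30}}\psi\circ g^l\Big)^2d\mu_x\longrightarrow\Big(\int\psi\,d\mu_x\Big)^2.$$
By the mean ergodic theorem, the Birkhoff limit of $\psi$ is $\mu_x$-almost everywhere constant. Hence $\mu_x$ is ergodic.
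\end{proof}

\subsection{The global statement}\label{ss.global}

\begin{proof}[Proof of Theorem \ref{t.global}]
Attach to each volume expanding class the interior of its neighborhood $V$. Attach to each sink a neighborhood that lies in the basin of its continuation, for all maps close to $f$.

A Hausdorff limit of chain transitive sets of maps converging to $f$ is chain transitive for $f$, so it lies in one class. By compactness of the Hausdorff topology, finitely many of these neighborhoods have the following property: for $g$ close to $f$, every compact chain transitive set of $g$ lies in one of them.

This applies to $\omega$-limit sets. So every orbit of $g=f\circ H$ converges to one of finitely many sinks, or eventually stays in one of finitely many sets $V$. Since $g$ preserves null sets, Theorem \ref{t.local} concludes the proof.
\end{proof}

\section{Tame diffeomorphisms and dimension three}

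In this section we deduce Theorems \ref{t.tame} and \ref{t.three}, using known results of $C^1$-generic dynamics. A generic $f$ has the following properties.
\begin{itemize}
\item[(G1)] Its periodic orbits are hyperbolic, and a chain recurrence class containing a periodic orbit is the homoclinic class of that orbit \cite{bc}.
\item[(G2)] Every ergodic measure $\mu$ is the weak limit of measures on periodic orbits that converge to $\operatorname{supp}\mu$ in the Hausdorff topology \cite{mane,abc2}.
\item[(G3)] If $f$ has finitely many sinks, then the only hyperbolic sinks of nearby maps are their continuations. This holds at the continuity points of the number of hyperbolic sinks, which is lower semicontinuous.
\item[(G4)] If $f$ has finitely many sinks and sources, every other class has a nontrivial dominated splitting \cite{abc1}.
\item[(G5)] If $f$ is not approximated by homoclinic tangencies, every class has a dominated splitting $E^s\oplus E^c_1\oplus\dots\oplus E^c_k\oplus E^u$. Here $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, either may be trivial, and $\dim E^c_i=1$ \cite{csy}.
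\end{itemize}
We denote by $F_Q$ the last bundle of the finest dominated splitting over a compact invariant set $Q$. We also use two facts valid for every $C^1$ diffeomorphism.
\begin{itemize}
\item[(F1)] Let $O_j$ be periodic orbits whose periods tend to infinity. Suppose that they converge to $Q$, and that their measures converge to $\mu$. If $\int\log|\det Df|_{F_Q}|\,d\mu\le0$, then there are $g_j\to f$ for which $O_j$ is a hyperbolic sink. Indeed, by \cite{bb} a small perturbation of the derivative along $O_j$ makes the exponents inside each bundle equal. One then adds a small contraction and applies Franks' lemma.
\item[(F2)] Let $\mu$ be an ergodic hyperbolic measure whose splitting into stable and unstable spaces is dominated. Then $\mu$ is supported on a homoclinic class, and is a limit of periodic measures of that class \cite[Proposition 1.4]{crovisier}.
\end{itemize}

The next lemma follows the argument of \cite{bdp}. For isolated classes it is well known.

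\begin{lemma}\label{l.generic}
Let $f$ be generic with finitely many sinks, and let $K$ be a chain recurrence class that is not a sink. If $K$ is isolated in the chain recurrent set, or if $\dim F_K\le2$, then $K$ is volume expanding.
\end{lemma}

\begin{proof}
This is clear if $K$ is a periodic orbit. Otherwise, suppose that the conclusion fails. Then some ergodic measure $\mu$ on $K$ satisfies $\int\log|\det Df|_{F_K}|\,d\mu\le0$.

We claim that $\mu$ is a limit of periodic measures supported in $K$. We may assume that $\mu$ is not periodic. If $K$ is isolated, the claim follows from (G2). Suppose that $\dim F_K\le2$, and let $Q=\operatorname{supp}\mu$. By (G2), (F1) and (G3), the sum of the exponents of $\mu$ along $F_Q$ is positive. Thus $F_Q\ne F_K$, and over $Q$ we have a dominated splitting $F_K=F'\oplus F_Q$ into lines. The exponent along $F'$ is negative, and by domination so are all the exponents outside $F_Q$. The claim now follows from (F2).

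By (G1), $K$ is the homoclinic class of each of these periodic orbits. Each of them therefore lies in horseshoes that are arbitrarily dense in $K$. These horseshoes contain periodic orbits that are almost as dense, and that spend most of their time near the given orbit. We obtain periodic orbits converging to $K$ whose measures converge to $\mu$. Then (F1) contradicts (G3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.tame}]
If $f$ is tame, it has finitely many sinks and all its classes are isolated, so Lemma \ref{l.generic} applies. In the second case, let $K$ be a class that is not a sink. By (G5), either $E^u\ne0$, and then $K$ is volume expanding, or $\dim F_K=1$, and then Lemma \ref{l.generic} applies. In both cases we conclude by Theorem \ref{t.global}. The last assertion follows because a transitive diffeomorphism has a single class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.three}]
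Suppose that $f$ is generic and has finitely many sinks and sources. Sources are volume expanding. By (G4), every class $K$ that is neither a sink nor a source satisfies $\dim F_K\le2$, so it is volume expanding by Lemma \ref{l.generic}. Theorem \ref{t.global} applies.
\end{proof}

\end{document}
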